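\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\renewcommand{\H}{\mathcal H}
\renewcommand{\S}{\mathcal S}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\left\|#1\right\|}
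\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Ghost Ideals and the Weak Expectation Property for Uniform Roe Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05, 46L55, 51F30, 05C80}

\begin{abstract}
Let $X$ be a metric space of bounded geometry. Nuclearity, exactness and
local reflexivity of the uniform Roe algebra $C^*_u(X)$ are each
equivalent to Yu's property A. Lance's theorem on group $C^*$-algebras
suggests that the weak expectation property (WEP) should be too. We show
that it is not: there is an expander whose uniform Roe algebra has the WEP.

The expander is made from random regular graphs. A spectral gap places a
projection with rank-one blocks in the ghost ideal, and we prove that this
projection generates the whole ideal. The proof rests on an entropy
inequality which applies to all choices of matrix coefficients at once.

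As an application, we obtain a free action of a finitely generated group
on a locally compact space whose reduced crossed product has the WEP and
differs from the full crossed product. By a theorem of Buss, Echterhoff
and Willett, no exact group has such an action.
\end{abstract}

\maketitle

\section{Introduction}

A $C^*$-algebra $\A\subseteq\B(\H)$ has the \textit{weak expectation
property}, or \textit{WEP}, if the inclusion of $\A$ in $\A^{**}$ extends
to a completely positive contraction $\B(\H)\to\A^{**}$. The choice of
faithful representation is immaterial. Nuclear algebras have the WEP, as
do many others, such as $\B(\H)$. However, Lance~\cite{Lance} proved that
the following conditions on a discrete group $\Gamma$ are equivalent:
\begin{quote}\it
\begin{itemize}
\item[i)] $\Gamma$ is amenable.
\item[ii)] $C^*_r(\Gamma)$ is nuclear.
\item[iii)] $C^*_r(\Gamma)$ has the WEP.
\end{itemize}
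\end{quote}
This paper concerns the problem of extending Lance's theorem from groups
to metric spaces and to dynamical systems.

For a metric space $X$ of bounded geometry, the counterpart of
$C^*_r(\Gamma)$ is the uniform Roe algebra $C^*_u(X)$, and the counterpart
of amenability is Yu's property A. Property A is equivalent to nuclearity
of $C^*_u(X)$ \cite{STY}, to its exactness and to its local reflexivity
\cite{Sako}, and to compactness of all its ghost operators \cite{RW}. Very
recently, Fu, Li and Zhang~\cite{FLZ} showed that it is also equivalent to
equality of the maximal and reduced Roe algebras. For the uniform algebras,
where that question was raised by Willett~\cite{Willett}, see Deng and
Tian~\cite{DT}. The WEP is missing from this list, and as far as we know it
has remained open whether it belongs there.

For crossed products, Buss, Echterhoff and Willett~\cite{BEW} proved that
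if $\Gamma$ is exact and $\mathcal D\rtimes_r\Gamma$ has the WEP, then the
full and reduced crossed products agree. In the introduction to that paper
they suggest that, for general $\Gamma$, the WEP of
$\mathcal D\rtimes_r\Gamma$ should be tied to some form of amenability of
the action.

We show that Lance's theorem fails in both settings.
Theorem~\ref{main} gives an expander whose uniform Roe algebra has the WEP.
Theorem~\ref{action} gives a free action on a locally compact space whose
reduced crossed product has the WEP, although the action is not amenable
and the full and reduced crossed products differ. We do not obtain an
example in which the space acted upon is compact.

Our starting point is an idea of Exel, Pitts and Zarikian~\cite{EPZ}.
Following Chou, Lau and Rosenblatt~\cite{CLR}, they take powers of an
averaging operator with a spectral gap to put a rank-one projection in the
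image of a Koopman representation. The ideal it generates is exotic,
meaning that it meets the coefficient algebra trivially, and it is of
type I. Thus one part of a non-amenable algebra is completely understood.
On an expander the same averaging produces the \textit{Kazhdan projection}
$P$, familiar from~\cite{HLS}. Modulo the compact operators, the ghosts
form an exotic ideal $\G$ containing $P$. We find expanders for which
nothing else lies in this ideal: $\G$ is generated by $P$. This supplies a
weak expectation on the summand $\G^{**}$ of the bidual. On the other
summand, one comes from Haagerup's multipliers on trees.

The main work is to identify $\G$. It amounts to proving that a
nearest-neighbour operator on our graphs which is positive on all balls of
bounded radius has only boundedly many substantially negative eigenvalues
(Theorem~\ref{outliers}). The closest results are those of
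Friedman~\cite{Friedman} and of Bordenave and Collins~\cite{BC}, which
locate the spectrum of a fixed polynomial in random permutation matrices.
In a uniform Roe algebra the coefficients are arbitrary bounded functions,
chosen after the graph, so these results do not apply. We use entropy
instead. The underlying count is Bowen's~\cite{Bowen}. The idea of testing
it on Gaussian fields to constrain eigenvectors is due to Backhausz andSzegedy~\cite{BS}, and Austin~\cite{Austin} has related annealed entropy to
temperedness for random unitary matrices.

Section~\ref{prelim} reduces the problem to one about the ghost ideal and
collects some facts on entropy. Section~\ref{results} constructs the graphs
and proves the main theorem. The last section treats crossed products, and
shows that large girth alone does not imply the WEP.

\section{Preliminaries}\label{prelim}

\subsection{Graph Spaces and Their Ghosts}

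We identify a graph with its vertex set, and write $\partial S$ for the set
of edges with exactly one endpoint in $S$.

\begin{definition}
A \textit{graph space} is a disjoint union $X=\bigsqcup_j X_j$ of finite
connected simple graphs of degree at most $4$, whose sizes $n_j=|X_j|$ and
girths tend to infinity. It carries a metric $d$ which is the graph metric
on each $X_j$, and for which $d(X_i,X_j)\to\infty$ as $i+j\to\infty$ with
$i\neq j$. We call $X$ an \textit{expander} if there is $h>0$ such that
$|\partial S|\geq h|S|$ whenever $S\subseteq X_j$ and $|S|\leq n_j/2$.
\end{definition}

Fix a graph space $X$. An operator $T$ on $\ell^2(X)$ has \textit{finite
propagation} if, for some $r$, its entries $T(x,y)$ vanish when $d(x,y)>r$.
The norm closure of these operators is the \textit{uniform Roe algebra}
$\A=C^*_u(X)$. It contains $\ell^\infty(X)$ and the compact operators $\K$.
Each of its elements is the sum of a compact operator and an operator which
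is block diagonal with respect to the $X_j$. An element of $\A$ is a
\textit{ghost} if its entries tend to zero at infinity in $X\times X$. The
ghosts form a closed ideal $\G$, and we let $\Lambda:\A\to\A/\G$ be the
quotient map.

For $S\subseteq X$, we write $\chi_S$ for the projection onto $\ell^2(S)$
and $T_S$ for the compression of $T$ to $\ell^2(S)$. We use the same
notation for operators on $\ell^2(X,\bbC^N)$, whose entries are
$N\times N$ matrices. For such an operator put
\[
 \norm{T}_\loc=\sup_R\ \limsup_{x\to\infty}\norm{T_{B(x,R)}}.
\]

\begin{lemma}\label{locnorm}
If $T\in M_N(\A)$, then $\norm{\Lambda(T)}=\norm{T}_\loc$.
\end{lemma}

\begin{proof}
The seminorm $\norm{\cdot}_\loc$ is $*$-invariant and dominated by the
operator norm. Let $B=B(x,R)$ and $B'=B(x,R+r)$. If $T$ has propagation at
most $r$, then $\norm{(ST)_B}\leq\norm{S_{B'}}\norm{T_{B'}}$ for every $S$.
Also $(T^*T)_B\geq (T_B)^*T_B$. Hence $\norm{\cdot}_\loc$ is a
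$C^*$-seminorm on $M_N(\A)$. It vanishes on $T$ exactly when the entries of
$T$ tend to zero along each band $\{d(x,y)\leq r\}$. The entries of
$T\in M_N(\A)$ outside a wide band are uniformly small, so the null space
is $M_N(\G)$. Uniqueness of the norm on a $C^*$-algebra finishes the proof.
\end{proof}

The \textit{Kazhdan projection} is $P=\bigoplus_jP_j$, where $P_j$ projects
onto the constant functions on $X_j$. The next lemma is the averaging
argument of \cite{CLR,EPZ} in its form for expanders.

\begin{lemma}\label{kazhdan}
If $X$ is an expander, then $P$ is a non-compact ghost. The closed ideal
$J$ of $\A$ generated by $P$ satisfies $\K\subseteq J\subseteq\G$, and
$J^{**}$ is a type I von Neumann algebra.
\end{lemma}

\begin{proof}
Let $\Delta$ be the direct sum of the graph Laplacians. By Cheeger's
inequality its spectrum lies in $\{0\}\cup[c,8]$ for some $c>0$. Thus
$(1-\Delta/8)^m\to P$ in norm, and $P\in\A$. The entries of $P_j$ equal
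$1/n_j$, so $P\in\G$. Since $P_1\in J$ and $\K$ is simple, $\K\subseteq J$.

Identify the range of $P$ with $\ell^2(\bbN)$. Then
$PJP=P\A P=\ell^\infty(\bbN)+\K(\ell^2(\bbN))$, whose bidual is of type I.
This bidual is the corner of $J^{**}$ determined by $P$, and $P$ has
central support $1$ in $J^{**}$.
\end{proof}

\subsection{Weak Expectations}

We abbreviate ``unital completely positive'' to UCP. We need the following
consequence of Haagerup's work on free groups; see \cite{Haagerup} and
\cite[Section~12.3]{BO}. There are finitely supported functions
$m_i:\{0,1,2,\dots\}\to\bbR$, with $m_i(0)=1$ and $m_i\to1$ pointwise, such
that on every tree, Schur multiplication by $m_i(d(x,y))$ has completely
bounded norm at most $1+1/i$. Indeed, on a tree $r^{d(x,y)}$ is a positive
definite kernel for $0<r<1$, and the indicator of $\{d(x,y)=l\}$ has
multiplier norm at most $2(l+1)$. One takes $r$ close to $1$ and truncates
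$r^{d(x,y)}$ at a large distance.

\begin{proposition}\label{reduction}
Let $X$ be a graph space. If $\G^{**}$ is injective, then $C^*_u(X)$ has
the WEP.
\end{proposition}

\begin{proof}
We have $\A^{**}=\G^{**}\oplus(\A/\G)^{**}$. By injectivity, the canonical
map $\A\to\G^{**}$ has a UCP extension to $\B(\ell^2(X))$. It remains to
extend $\Lambda:\A\to(\A/\G)^{**}$.

For $T\in\B(\ell^2(X))$, let $\Phi_i(T)$ have entries
$m_i(d(x,y))T(x,y)$. This operator has finite propagation, so it lies in
$\A$. For fixed $R$ and all but finitely many $x$, the ball $B(x,R)$ is
isometric to a tree. Therefore $\norm{\Phi_i(T)}_\loc\leq(1+1/i)\norm{T}$,
and the same holds for matrices over $\B(\ell^2(X))$. By
Lemma~\ref{locnorm}, $\norm{\Lambda\circ\Phi_i}_{cb}\leq1+1/i$.

Let $\Phi:\B(\ell^2(X))\to(\A/\G)^{**}$ be a point-weak$^*$ cluster point
of these maps. It is unital and completely contractive, hence UCP. If $T$
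has finite propagation, then $\Phi_i(T)\to T$ in norm. So $\Phi$ extends
$\Lambda$.
\end{proof}

\subsection{A Little Information Theory}

We write $H$ for Shannon entropy and $I$ for mutual information; see
\cite{Gray} for the standard facts used below. The \textit{total
correlation} $\TC(Z)$ of a finite family $Z=(Z_x)$ of random variables is
the relative entropy of its law with respect to the product of its
marginals. When the $Z_x$ take finitely many values,
\[
 \TC(Z)=\sum_xH(Z_x)-H(Z).
\]
Neither $I$ nor $\TC$ increases when each variable is replaced by a
function of itself.

Let $V$ be a finite simple graph, and let $M$ be a positive definite
operator on $\ell^2(V,\bbR^N)$. Write $M_x$ for its compression to a vertex
$x$, and $M_e$ for its compression to the two endpoints of an edge $e$. Set
\[
 \Psi(M)=\sum_e\log\det M_e-\sum_x(\deg x-1)\log\det M_x,
 \qquad
 \widehat M=\sum_eM_e^{-1}-\sum_x(\deg x-1)M_x^{-1},
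\]
where the inverses are extended by zero. The function $\Psi$ is the Bethe
approximation to $\log\det$. Its derivative is
\begin{equation}\label{gradient}
 \frac{d}{d\theta}\Big|_{\theta=0}\Psi(M+\theta K)=\tr(\widehat MK).
\end{equation}
If $Y=(Y_x)$ is a centred Gaussian family with covariance $M$, the formula
for the entropy of a Gaussian gives
\begin{equation}\label{gauss}
 \TC(Y)-\sum_{\{x,y\}\text{ an edge}}I(Y_x;Y_y)
 =\tfrac12\big(\Psi(M)-\log\det M\big).
\end{equation}

An operator $Q$ is \textit{nearest-neighbour} if $Q(x,y)=0$ unless $x$ and
$y$ are equal or adjacent. The following fact about Gaussian Markov fields
is well known.

\begin{lemma}\label{tree}
Let $V$ be a finite tree, $Q$ a positive definite nearest-neighbour
operator on $\ell^2(V,\bbR^N)$, and $M=Q^{-1}$. Then $\widehat M=Q$.
\end{lemma}

\begin{proof}
Let $p$ be the density of the Gaussian $Y$ with covariance $M$, and let
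$p_x$ and $p_e$ be its marginals on vertices and edges. Suppose $z$ is a
leaf, joined to $y$ by the edge $e$. The conditional density of $Y_z$ given
all other coordinates depends only on $Y_y$, so it equals $p_e/p_y$. The
inverse covariance of the other coordinates is a Schur complement of $Q$,
which is again nearest-neighbour. By induction,
$p=\prod_ep_e\prod_xp_x^{1-\deg x}$. Now compare the quadratic forms in the
exponents.
\end{proof}

\section{Main Results}\label{results}

We first isolate two properties of random graphs. One will control
eigenvectors concentrated on small sets, and the other will control
eigenvectors which are spread out.

\subsection{Existence of Generic Expanders}

\begin{definition}\label{generic}
A graph space $X$ is \textit{generic} if it satisfies the following
conditions.
\begin{enumerate}
\item[(a)] For each $\eps>0$ there is $\delta>0$ such that, for all large
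$j$, every $S\subseteq X_j$ with $|S|\leq\delta n_j$ spans at most
$(1+\eps)|S|$ edges.
\item[(b)] For each $q\in\bbN$ and $\eps>0$ there is $\delta>0$ such that,
for all large $j$, every random function $Z:X_j\to\{1,\dots,q\}$ with
$\sum_{x\neq y}I(Z_x;Z_y)\leq\delta n_j^2$ satisfies
\[
 \sum_{\{x,y\}\text{ an edge}}I(Z_x;Z_y)\leq\TC(Z)+\eps n_j.
\]
\end{enumerate}
\end{definition}

Both conditions pass to subsequences of $(X_j)$.

Let $\sigma_1,\sigma_2$ be permutations of a set $V$ with $n$ elements.
They define a $4$-regular multigraph, with one edge from $x$ to $\sigma_ix$
for each $x$ and $i$. Given a colouring $c:V\to\{1,\dots,p\}$ and a
uniformly distributed point $\mathbf x\in V$, let $\nu_0^c$ be the law of
$c(\mathbf x)$. For $i=1,2$, let $\nu_i^c$ be the law of
$(c(\mathbf x),c(\sigma_i\mathbf x))$. We call
$\nu^c=(\nu_0^c,\nu_1^c,\nu_2^c)$ the \textit{type} of $c$. For each $p$
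there are at most $(n+1)^{2p^2}$ possible types. Following~\cite{Bowen},
put
\[
 F(\nu)=H(\nu_1)+H(\nu_2)-3H(\nu_0).
\]

\begin{lemma}\label{count}
Choose $\sigma_1,\sigma_2$ independently and uniformly. With probability
tending to $1$ as $n\to\infty$, the following holds:
\begin{equation}\label{countbound}
 \#\big\{c:V\to\{1,\dots,p\}:\nu^c=\nu\big\}\leq(n+1)^{6p^2}e^{nF(\nu)}
 \quad\text{for all $p$ and all types $\nu$.}
\end{equation}
\end{lemma}

\begin{proof}
Fix $p$ and $\nu$, and let $N_i$ be the multinomial coefficient with lower
entries $n\nu_i$. There are $N_0$ colourings with $\nu_0^c=\nu_0$. For each
of them, the number of permutations $\sigma_i$ giving $\nu_i^c=\nu_i$ is
\[
 \prod_a\big((n\nu_0(a))!\big)^2\Big/\prod_{a,b}(n\nu_i(a,b))!
 =n!\,N_i/N_0^2.
\]
We have $N_i\leq e^{nH(\nu_i)}$ and $N_0\geq(n+1)^{-p}e^{nH(\nu_0)}$. So
the expected number of colourings of type $\nu$ is
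$N_1N_2/N_0^3\leq(n+1)^{3p}e^{nF(\nu)}$. By Markov's inequality,
\eqref{countbound} fails with probability at most
$\sum_{p\geq1}(n+1)^{2p^2+3p-6p^2}$, which tends to $0$.
\end{proof}

In the next lemma the laws of the $Z_x$ may depend on $x$ in any way. This
is what will allow arbitrary coefficients later. The dependence is dealt
with by taking many independent copies of $Z$.

\begin{lemma}\label{information}
Given $q\in\bbN$ and $\eps>0$, there are $\delta>0$ and $n_0$ with the
following property. Suppose that $n\geq n_0$ and \eqref{countbound} holds.
If $Z:V\to\{1,\dots,q\}$ is a random function with
$\sum_{x\neq y}I(Z_x;Z_y)\leq\delta n^2$, then
\[
 \sum_{i=1}^2\sum_{x\in V}I(Z_x;Z_{\sigma_ix})\leq\TC(Z)+\eps n.
\]
\end{lemma}

\begin{proof}
Choose $m$ with $(2q^2\log(m+1)+3)/m\leq\eps/2$. Let $Z^1,\dots,Z^m$ be
independent copies of $Z$, and put $c(x)=(Z^1_x,\dots,Z^m_x)$. This is a
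random colouring with $p=q^m$ colours. Conditioning on its type and using
\eqref{countbound}, we get
\begin{equation}\label{Hc}
 mH(Z)=H(c)\leq8p^2\log(n+1)+n\,\bbE F(\nu^c).
\end{equation}
Let $\bar\nu_i=\bbE\nu_i^c$, and let $\mathbf x$ be a uniform point of $V$
independent of $c$.

For $i=1,2$, the measure $\bar\nu_i$ is the law of
$W=(c(\mathbf x),c(\sigma_i\mathbf x))$. View $W$ as a list of $m$ elements
of $\{1,\dots,q\}^2$. Given $\mathbf x$, its entries are independent and
identically distributed. Hence, given the histogram of the list, $W$ is
independent of $\mathbf x$. There are at most $(m+1)^{q^2}$ histograms, so
$I(W;\mathbf x)\leq q^2\log(m+1)$. By concavity of entropy,
\begin{equation}\label{edgeterm}
 \bbE H(\nu_i^c)\leq H(W)=H(W\mid\mathbf x)+I(W;\mathbf x)
 \leq\frac mn\sum_xH(Z_x,Z_{\sigma_ix})+q^2\log(m+1).
\end{equation}

Next, $I(c(x);c(y))=mI(Z_x;Z_y)$. By the inequalities of Pinsker and
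Cauchy--Schwarz, for each colour $a$ the variance of $\nu_0^c(a)$ is at
most $1/n+\sqrt{m\delta}$. Entropy is uniformly continuous on the
probability vectors with $p$ entries. So if $\delta$ is small and $n$ is
large, in terms of $q$ and $m$ only, then
\begin{equation}\label{vertexterm}
 \bbE H(\nu_0^c)\geq H(\bar\nu_0)-1\geq H(c(\mathbf x)\mid\mathbf x)-1
 =\frac mn\sum_xH(Z_x)-1.
\end{equation}
Insert \eqref{edgeterm} and \eqref{vertexterm} in \eqref{Hc} and divide by
$m$. For large $n$ this gives
\[
 H(Z)\leq\sum_{i,x}H(Z_x,Z_{\sigma_ix})-3\sum_xH(Z_x)+\eps n
 =\sum_xH(Z_x)-\sum_{i,x}I(Z_x;Z_{\sigma_ix})+\eps n.\qedhere
\]
\end{proof}

\begin{proposition}\label{exist}
There is a generic expander $X$ for which the ratio of the diameter of
$X_j$ to its girth is bounded.
\end{proposition}

\begin{proof}
Let $V$ be the multigraph defined by two independent uniform permutations
of $n$ points. In addition to \eqref{countbound}, each of the following
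three events has probability tending to $1$.

First, $|\partial S|\geq|S|/4$ whenever $|S|\leq n/2$. This follows from
Friedman's theorem~\cite{Friedman}, by which the second eigenvalue of the
adjacency matrix is at most $7/2$ with probability tending to $1$.

Second, there are at most $n^{2/3}$ cycles of length at most
$g=\lfloor\frac12\log_4n\rfloor$, counting loops and double edges. Indeed,
a cycle of length $l\leq g$ imposes $l$ distinct conditions of the form
$\sigma_ix=y$. The expected number of such cycles is therefore at most
$4^ln^l(n-l)^{-l}\leq2\cdot4^l$, and the sum over $l\leq g$ is at most
$3\sqrt n$.

Third, fix $\eps>0$ and choose $\delta=\delta(\eps)$ with
$4e\delta^\eps\leq1/2$. Then every $S$ with $|S|\leq\delta n$ spans at most
$(1+\eps)|S|$ edges. To see this, note that a given set of size $s$ spans
at least $t$ edges with probability at most $\binom{2s}{t}(s/n)^t$. So the
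probability of failure is at most
\[
 \sum_{1\leq s\leq\delta n}\binom ns4^s(s/n)^{(1+\eps)s}
 \leq\sum_{1\leq s\leq\delta n}\big(4e(s/n)^\eps\big)^s,
\]
and this tends to $0$ by dominated convergence.

For each $j$, choose a large $n\geq j$ and a multigraph $V$ for which all
these events occur, the third for $\eps=1,\frac12,\dots,\frac1j$. Delete
one edge from each cycle of length at most $g$. This removes
$t\leq n^{2/3}$ edges; write $\partial'$ for the boundary in what remains.
We restore expansion by a standard pruning argument. Let $V_0$ be a largest
set, possibly empty, with $|V_0|\leq n/2$ and
$|\partial'V_0|\leq|V_0|/8$. Then $|V_0|/4\leq|V_0|/8+t$, so $|V_0|\leq8t$.
Let $X_j$ be obtained by deleting $V_0$ as well.

Let $S\subseteq X_j$ be non-empty, with $|S|\leq|X_j|/2$. If
$|S|+|V_0|\leq n/2$, then $|\partial'(S\cup V_0)|>(|S|+|V_0|)/8$ by
maximality, so $S$ has more than $|S|/8$ boundary edges in $X_j$. Otherwise
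$|S|\geq n/2-8t$, and the number of boundary edges is at least
$|S|/4-t-4|V_0|\geq|S|/8$, as $n$ is large. Thus the $X_j$ form an
expander. Their diameters are $O(\log n)$, while their girths exceed $g$.

Condition (a) is inherited from $V$. For (b), extend $Z$ to $V$ by a
constant and apply Lemma~\ref{information}. The total correlation is
unchanged, the extra edges contribute non-negative terms to the left side,
and $n_j\geq n/2$.
\end{proof}

\subsection{Scarcity of Negative Eigenvalues}

In this subsection $X$ is a generic graph space and $N$ is fixed. We work
with real scalars. The complex case is included by regarding $\bbC^N$ as
$\bbR^{2N}$.

\begin{definition}
Let $Q=(Q_j)$ be a bounded sequence of symmetric nearest-neighbour
operators on the spaces $\ell^2(X_j,\bbR^N)$, and put
$\norm Q=\sup_j\norm{Q_j}$. We call $Q$ \textit{locally positive} if there
is $\eps\in(0,1]$ with the following property: for every $R$, and for all
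sufficiently large $j$, we have $Q_B\geq\eps$ for every ball
$B\subseteq X_j$ of radius $R$.
\end{definition}

Fix such a $Q$ and such an $\eps$. We omit the index $j$ when it is clear
from the context.

\begin{lemma}\label{smallsets}
There is $\delta_0>0$ such that, for all large $j$, we have $Q_S\geq0$
whenever $S\subseteq X_j$ and $|S|\leq\delta_0n_j$.
\end{lemma}

\begin{proof}
Choose $\gamma>0$ and $R\in\bbN$ so that $p=(1-1/R)/(1+2\gamma)$ satisfies
$2(1-p)\norm Q\leq\eps$. Let $\delta_0$ be given by
Definition~\ref{generic}(a) for $\gamma$. For large $j$, each non-empty
$U\subseteq S$ spans at most $(1+2\gamma)(|U|-1)$ edges. Indeed, if $|U|$
is less than the girth then $U$ spans a forest, and otherwise
$(1+\gamma)|U|\leq(1+2\gamma)(|U|-1)$.

By a theorem of Edmonds~\cite{Edmonds}, a non-negative function on the
edges of a graph is a convex combination of indicators of forests if its
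sum over the edges spanned by $U$ is at most $|U|-1$ for every non-empty
vertex set $U$. So there is a random forest on $S$ which contains each edge
spanned by $S$ with probability $1/(1+2\gamma)$.

Choose a root in each component of the forest, and independently choose $a$
uniformly modulo $R$. Delete every edge whose endpoint farther from the
root has depth congruent to $a$. Each edge spanned by $S$ is now present
with probability $p$. Each remaining component $C$ lies in a ball of radius
$R$. For large $j$ this ball spans a tree, so $C$ contains all the edges of
$X_j$ between its vertices. Hence $\bigoplus_CQ_C$ is obtained from $Q_S$
by erasing the entries on the absent edges, and $\bigoplus_CQ_C\geq\eps$.

Let $D$ be the diagonal part of $Q_S$. Taking expectations gives
$D+p(Q_S-D)\geq\eps$. Therefore $Q_S\geq\eps-2(1-p)\norm Q\geq0$.
\end{proof}

\begin{lemma}\label{spread}
Given $\lambda,\gamma>0$, there is $\delta>0$ such that the following holds
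for all large $j$. If $\xi$ is a unit eigenvector of $Q_j$ with eigenvalue
at most $-\lambda$, then $\norm{\chi_S\xi}\leq\gamma$ whenever
$|S|\leq\delta n_j$.
\end{lemma}

\begin{proof}
Choose $L\in\bbN$ with $\norm Q/\sqrt L\leq\lambda\gamma^2$, and put
$\delta=5^{-L}\delta_0$. Let $S_l$ be the $l$-neighbourhood of $S$, so that
$|S_l|\leq\delta_0n_j$ for $l\leq L$. For some $0\leq l<L$, the vector
$\zeta=\chi_{S_{l+1}\setminus S_l}\xi$ has $\norm\zeta^2\leq1/L$. Put
$\xi'=\chi_{S_l}\xi$. Since $Q$ is nearest-neighbour,
Lemma~\ref{smallsets} gives
\[
 0\leq\ip{Q\xi',\xi'}=\ip{Q\xi,\xi'}-\ip{Q\zeta,\xi'}
 \leq-\lambda\norm{\xi'}^2+\norm Q/\sqrt L.
\]
Thus $\norm{\chi_S\xi}\leq\norm{\xi'}\leq\gamma$.
\end{proof}

We now use the second condition in Definition~\ref{generic}. The next lemma
shows that $\Psi$ is asymptotically an upper bound for $\log\det$. The one
after it shows that this bound is attained at an approximate inverse of
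$Q$.

\begin{lemma}\label{bethe}
Let $M_j$ be symmetric operators on $\ell^2(X_j,\bbR^N)$. Suppose there are
constants $c,C>0$ with $M_j\geq c$ and $(M_j)_x\leq C$ for all $j$ and $x$,
and suppose $\norm{M_j}=o(n_j)$. Then
\[
 \log\det M_j\leq\Psi(M_j)+o(n_j).
\]
\end{lemma}

\begin{proof}
Let $Y$ be the centred Gaussian family with covariance $M=M_j$, and write
$n=n_j$. For $x\neq y$, the covariance of $(Y_x,Y_y)$ belongs to the
compact set $\mathcal C$ of symmetric $2N\times2N$ matrices lying between
$c$ and $2C$. On $\mathcal C$, the mutual information $I(Y_x;Y_y)$ is a
continuous function which vanishes when $M(x,y)=0$. In the Hilbert--Schmidt
norm,
\[
 \frac1{n^2}\sum_{x,y}\norm{M(x,y)}_2^2=\frac{\tr M^2}{n^2}
 \leq\frac{NC\norm M}{n}\longrightarrow0.
\]
It follows that $\sum_{x\neq y}I(Y_x;Y_y)=o(n^2)$.

Take an increasing sequence of finite Borel partitions of $\bbR^N$ which
generates the Borel sets. For any one of them, let $Z_x$ be the cell
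containing $Y_x$. Then $I(Z_x;Z_y)$ is a continuous function on
$\mathcal C$, and it increases to $I(Y_x;Y_y)$ as the partition is refined.
Given $\gamma>0$, Dini's theorem provides a partition, independent of $j$,
for which the difference is at most $\gamma$ throughout $\mathcal C$.

Since $I(Z_x;Z_y)\leq I(Y_x;Y_y)$, Definition~\ref{generic}(b) applies to
$Z$ for large $j$. Summing over the edges, of which there are at most $2n$,
we obtain
\[
 \sum I(Y_x;Y_y)\leq\sum I(Z_x;Z_y)+2\gamma n
 \leq\TC(Z)+3\gamma n\leq\TC(Y)+3\gamma n.
\]
As $\gamma$ was arbitrary, the lemma follows from \eqref{gauss}.
\end{proof}

Fix a strictly positive $C^1$ function $f$ on $\bbR$ with $f(s)=1/s$ for
$s\geq\eps$, and put $\Sigma_j=f(Q_j)$. These operators are bounded above
and below by positive constants independent of $j$.

\begin{lemma}\label{equality}
We have $\|\widehat{\Sigma_j}-Q_j\|\to0$ and
$\Psi(\Sigma_j)=\log\det\Sigma_j+o(n_j)$.
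\end{lemma}

\begin{proof}
Let $B=B(x,R)$ and $y,z\in B(x,1)$. For a polynomial $g$ of degree less
than $R$, we have $g(Q)(y,z)=g(Q_B)(y,z)$. So for any continuous $g$,
polynomial approximation gives
\begin{equation}\label{locality}
 \norm{g(Q)(y,z)-g(Q_B)(y,z)}\longrightarrow0\quad\text{as }R\to\infty,
\end{equation}
uniformly in $j,x,y,z$.

For fixed $R$ and large $j$, the ball $B$ spans a tree and
$f(Q_B)=Q_B^{-1}$. By Lemma~\ref{tree}, applied to this tree,
$\widehat{f(Q_B)}=Q_B$. The row of $\widehat M$ at $x$ depends only on the
compression of $M$ to $B(x,1)$. The dependence is uniformly continuous on
operators bounded above and below by fixed positive constants. Thus
\eqref{locality}, with $g=f$, shows that the entries of
$\widehat\Sigma-Q$ tend to zero uniformly as $j\to\infty$. This operator is
nearest-neighbour, so its norm tends to zero as well.

For the second assertion, put $Q^t=1+t(Q-1)$ and $\Sigma^t=f(Q^t)$ for
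$0\leq t\leq1$. Each $Q^t$ is locally positive with the same $\eps$. The
derivative $\dot\Sigma^t=(Q-1)f'(Q^t)$ is bounded uniformly in $j$ and $t$.
Let $h(s)=s-1/f(s)$. By \eqref{gradient},
\[
 \frac d{dt}\big(\Psi(\Sigma^t)-\log\det\Sigma^t\big)
 =\tr\big((\widehat{\Sigma^t}-Q^t)\dot\Sigma^t\big)
 +\tr\big(h(Q^t)\dot\Sigma^t\big).
\]
Both terms are $O(n_j)$, uniformly in $t$. For fixed $t$, the first is
$o(n_j)$, by the first assertion applied to $Q^t$. Since $h$ vanishes on
$[\eps,\infty)$, applying \eqref{locality} to $Q^t$ and $g=h^2$ gives
$\tr h(Q^t)^2=o(n_j)$. So the second term is $o(n_j)$ too, by
Cauchy--Schwarz. At $t=0$ we have $\Sigma^0=1$, where both $\Psi$ and
$\log\det$ vanish. Integrate over $t$ and use dominated convergence.
\end{proof}

\begin{theorem}\label{outliers}
Let $X$ be a generic graph space, let $Q$ be locally positive, and let
$\lambda>0$. Then the number of eigenvalues of $Q_j$ in
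$(-\infty,-\lambda]$, counted with multiplicity, is bounded independently
of $j$.
\end{theorem}

\begin{proof}
Suppose not. After passing to a subsequence, $Q_j$ has orthonormal
eigenvectors $\xi_1,\dots,\xi_m$ with eigenvalues at most $-\lambda$, where
$m=m_j\to\infty$. Write $n=n_j$. Take $\gamma=\lambda/(4\norm Q)$, and let
$\delta$ be as in Lemma~\ref{spread}. Put
\[
 \rho=\frac1m\sum_{l=1}^m\xi_l\xi_l^{*},\qquad
 S=\{x:\tr\rho_x>1/(\delta n)\},\qquad
 K=n(1-\chi_S)\rho(1-\chi_S).
\]
Since $\tr\rho=1$, we have $|S|\leq\delta n$. So for large $j$, replacing
$\xi_l$ by $(1-\chi_S)\xi_l$ changes $\ip{Q\xi_l,\xi_l}$ by at most
$2\gamma\norm Q=\lambda/2$. Consequently
\begin{equation}\label{K}
 K\geq0,\qquad K_x\leq1/\delta,\qquad\tr K\leq n,\qquad
 \norm K\leq n/m,\qquad\tr(QK)\leq-\lambda n/2.
\end{equation}

Fix $\theta\in(0,1]$. The operators $\Sigma+\theta K$ satisfy the
hypotheses of Lemma~\ref{bethe}. The blocks $K_x$ and $K_e$ are positive
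and uniformly bounded, and $\Sigma$ is uniformly bounded below. Hence each
term in the definition of $\Psi(\Sigma+sK)$ has a uniformly bounded second
derivative for $s\in[0,1]$. By Taylor's theorem and \eqref{gradient}, there
is $C$, independent of $j$ and $\theta$, such that
\begin{align*}
 \log\det\Sigma\leq\log\det(\Sigma+\theta K)
 &\leq\Psi(\Sigma+\theta K)+o(n)\\
 &\leq\Psi(\Sigma)+\theta\tr(\widehat\Sigma K)+C\theta^2n+o(n)\\
 &=\log\det\Sigma+\theta\tr(QK)+C\theta^2n+o(n).
\end{align*}
The last step uses Lemma~\ref{equality} and $\tr K\leq n$. Divide by $n$
and let $j\to\infty$. By \eqref{K} we get
$0\leq-\theta\lambda/2+C\theta^2$, which is false for small $\theta$.
\end{proof}

\subsection{The Ghost Ideal of a Generic Expander}

We can now show that the inclusion $J\subseteq\G$ of Lemma~\ref{kazhdan} is
an equality. The passage from nearest-neighbour operators to the whole
algebra is Pisier's linearization argument~\cite{Pisier}.

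\begin{theorem}\label{ghosts}
If $X$ is a generic expander, then the ghost ideal of $C^*_u(X)$ is
generated by the Kazhdan projection. In particular, it is of type I.
\end{theorem}

\begin{proof}
Let $\pi:\A\to\A/J$ be the quotient map, and represent $\A/J$ faithfully
and unitally on a Hilbert space $\H$. Let $\S\subseteq\A$ be the operator
system of nearest-neighbour operators. We claim that for self-adjoint
$Q\in M_N(\S)$,
\begin{equation}\label{claim}
 \Lambda(Q)\geq0\implies\pi(Q)\geq0.
\end{equation}

Suppose $\Lambda(Q)\geq0$, and fix $\eps\in(0,1]$. By Lemma~\ref{locnorm},
the local seminorm of $\norm Q-Q$ is at most $\norm Q$. It follows that
$Q+2\eps$ is locally positive. Let $T=\bigoplus_jT_j$ be the negative part
of $Q+3\eps$. By Theorem~\ref{outliers}, there is $m$ such that for all $j$,
\[
 T_j=\sum_{l=1}^m\mu_{jl}\,\xi_{jl}\xi_{jl}^*,\qquad0\leq\mu_{jl}\leq\norm Q.
\]
Here each $\xi_{jl}$ is either zero or a unit eigenvector of $Q_j+2\eps$
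with eigenvalue at most $-\eps$.

Given $\gamma>0$, take $\delta$ from Lemma~\ref{spread}, applied to
$Q+2\eps$ with $\lambda=\eps$. Obtain $\xi'_{jl}$ from $\xi_{jl}$ by
setting it to zero at the points where
$\norm{\xi_{jl}(x)}^2>1/(\delta n_j)$. There are at most $\delta n_j$ such
points, so $\|\xi_{jl}-\xi'_{jl}\|\leq\gamma$ for large $j$. The function
\[
 a_l(x)=\sqrt{\mu_{jl}n_j}\;\xi'_{jl}(x)\qquad(x\in X_j)
\]
is bounded on $X$. Regard it as a column with entries in $\ell^\infty(X)$.
Then $a_lPa_l^*\in M_N(J)$, and its $j$-th block is
$\mu_{jl}\xi'_{jl}(\xi'_{jl})^*$. So $T-\sum_la_lPa_l^*$ is within
$2m\gamma\norm Q$ of a finite-rank operator. Since $\K\subseteq J$ and
$\gamma$ was arbitrary, $T\in M_N(J)$. Hence $\pi(Q)\geq-3\eps$. Letting
$\eps\to0$ proves \eqref{claim}.

By \eqref{claim}, the rule $\Lambda(Q)\mapsto\pi(Q)$ gives a well-defined
UCP map on $\Lambda(\S)$. By Arveson's theorem it extends to a UCP map
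$\Theta:\A/\G\to\B(\H)$. Partition the edges of $X$ into finitely many
matchings. Each matching defines a permutation unitary in $\S$, which
exchanges the endpoints of its edges and fixes all other points. Let
$\mathcal U$ consist of these unitaries and the unitaries of
$\ell^\infty(X)$. Then $\mathcal U$ and $\K$ generate $\A$.

For $u\in\mathcal U$, the operator $\Theta(\Lambda(u))=\pi(u)$ is unitary,
so $\Lambda(u)$ lies in the multiplicative domain of $\Theta$. Thus
$\Theta$ is a $*$-homomorphism, and $\Theta\circ\Lambda=\pi$. It follows
that $\G\subseteq J$. Lemma~\ref{kazhdan} gives the remaining assertions.
\end{proof}

\begin{theorem}\label{main}
There is a metric space $X$ of bounded geometry, without property A, such
that $C^*_u(X)$ has the weak expectation property. Any generic expander is
such a space.
\end{theorem}

\begin{proof}
Generic expanders exist by Proposition~\ref{exist}. For such a space,
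$\G^{**}$ is of type I by Theorem~\ref{ghosts} and Lemma~\ref{kazhdan}, so
it is injective. By Proposition~\ref{reduction}, $C^*_u(X)$ has the WEP. On
a space with property A every ghost is compact (see \cite{RW}), whereas $P$
is a non-compact ghost.
\end{proof}

\begin{remark}
By \cite{STY}, $C^*_u(X)$ is the reduced $C^*$-algebra of the coarse
groupoid of $X$, and this groupoid is amenable exactly when $X$ has
property A. So Lance's theorem also fails for principal Hausdorff \'etale
groupoids with compact unit space.
\end{remark}

Our methods leave the following questions unanswered.

\begin{question}
Is there a non-exact group $\Gamma$ for which
$C^*_u(\Gamma)=\ell^\infty(\Gamma)\rtimes_r\Gamma$ has the WEP?
\end{question}

\begin{question}
Does the (non-uniform) Roe algebra of a generic expander have the WEP? The
proof of Theorem~\ref{outliers} requires the size $N$ of the coefficients
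to be independent of $j$.
\end{question}

\section{Applications}

We now transfer Theorem~\ref{main} to group actions. We then show that some
hypothesis on the ghost ideal is needed in Proposition~\ref{reduction}.

\subsection{The Suggestion of Buss, Echterhoff and Willett}

We use two further results. The first is due to Osajda~\cite{Osajda}.
Suppose a sequence of finite connected graphs has bounded degree, girth
tending to infinity, and bounded ratio of diameter to girth. Then the
members of some subsequence embed isometrically in the Cayley graph of a
single finitely generated group. The second is due to
Kirchberg~\cite{Kirchberg}: a $C^*$-algebra $\B$ has the WEP if and only if
$\B\odot C^*(\bbF_\infty)$ has a unique $C^*$-norm.

\begin{theorem}\label{action}
There is a free action of a finitely generated group $\Gamma$ on a locally
compact, $\sigma$-compact Hausdorff space $U$ such that
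$C_0(U)\rtimes_r\Gamma$ has the WEP, while the canonical map
\[
 C_0(U)\rtimes_f\Gamma\longrightarrow C_0(U)\rtimes_r\Gamma
\]
is not injective. In particular, the action is not amenable.
\end{theorem}

\begin{proof}
Apply Osajda's theorem to the expander of Proposition~\ref{exist}, and pass
to the resulting subsequence, which is still a generic expander. Give the
group $\Gamma$ its right-invariant word metric. After translating the
graphs far apart, we may regard $X$ as a metric subspace of $\Gamma$. Under
the usual identification $C^*_u(\Gamma)=\ell^\infty(\Gamma)\rtimes_r\Gamma$,
the corner determined by $\chi_X$ is $C^*_u(X)$.

The closure of $X$ in $\beta\Gamma$ is compact and open. Let $U$ be the
union of its translates. The action on $U$ is free, since the action on
$\beta\Gamma$ is. The algebra $\B=C_0(U)\rtimes_r\Gamma$ is the ideal
generated by $\chi_X$, so $C^*_u(X)$ is a full corner of $\B$.

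Consider the quotient map
$\B\otimes_{\max}C^*(\bbF_\infty)\to\B\otimes_{\min}C^*(\bbF_\infty)$. On
both sides, the corner determined by $\chi_X\otimes1$ is a $C^*$-completion
of $C^*_u(X)\odot C^*(\bbF_\infty)$. By Theorem~\ref{main} and Kirchberg's
theorem, the map is injective on this corner. The corner is full, so the
map is injective, and $\B$ has the WEP.

Finally, for an expander with girth tending to infinity which is
isometrically embedded in $\Gamma$, the proof of \cite[Lemma~4.7]{BEW}
shows that
$\ell^\infty(\Gamma)\rtimes_f\Gamma\to\ell^\infty(\Gamma)\rtimes_r\Gamma$
is not injective on the corner determined by $\chi_X$. This corner lies in
the ideal $C_0(U)\rtimes_f\Gamma$.
\end{proof}

\subsection{Large Girth Does Not Imply the WEP}

The graph space below is made from the finite quotients used by
Willett~\cite{Willett}. We rely on the fact that $C^*(\bbF_2)$ does not
have the WEP. This follows from the negative solution of Connes' embedding
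problem~\cite{JNVWY} and the equivalences in~\cite{Kirchberg}.

\begin{proposition}
There is a graph space whose uniform Roe algebra does not have the WEP.
\end{proposition}

\begin{proof}
Let $\Gamma_j$ be the quotient of $\bbF_2$ by the intersection of all its
normal subgroups of index at most $j$. After discarding finitely many
terms, the Cayley graphs of the $\Gamma_j$ form a graph space $X$. Let
$\lambda_j$ be the left regular representation of $\Gamma_j$. By a theorem
of Lubotzky and Shalom~\cite{LS} (see also \cite[Section~2]{Willett}),
$\norm{\lambda_j(a)}\to\norm a$ for every $a\in C^*(\bbF_2)$. So
$a\mapsto(\lambda_j(a))_j$ embeds $C^*(\bbF_2)$ in the norm ultraproduct of
the algebras $\B(\ell^2(\Gamma_j))$ along a free ultrafilter.

Let $E_j$ be the UCP map on $\B(\ell^2(\Gamma_j))$ which averages over
conjugation by right translations. For a function $b$ on $\Gamma_j$, it
sends $b\lambda_j(g)$ to $\lambda_j(g)$ multiplied by the mean of $b$.
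Hence $T\mapsto(E_j(T_{\Gamma_j}))_j$ is a UCP map from $C^*_u(X)$ into the
copy of $C^*(\bbF_2)$ in the ultraproduct. It is a left inverse for the
$*$-homomorphism $a\mapsto\bigoplus_j\lambda_j(a)$ from $C^*(\bbF_2)$ to
$C^*_u(X)$. Composing its bidual with a weak expectation for $C^*_u(X)$
would give a weak expectation for $C^*(\bbF_2)$, which is impossible.
\end{proof}

\end{document}
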